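\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}

\title[Constant mean curvature spheres]{Constant mean curvature spheres under sharp curvature bounds via a monotonicity trick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed Riemannian three-manifold with scalar curvature $R$ contains a branched immersed sphere of constant mean curvature $H>0$ whenever $R+\frac32H^2>0$. If $\Ric+\frac12H^2g>0$, it contains one without branch points. Both bounds are sharp. The second result proves the immersed form of a conjecture of Rosenberg and Smith.
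\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian three-manifold and let $H>0$. Passing to a double cover, we may take $M$ oriented. We study the system
\begin{equation}\label{eq}
\nabla_xu_x+\nabla_yu_y=-H\,u_x\times u_y,\qquad u:S^2\to M,
\end{equation}
where $z=x+iy$ is a conformal coordinate. A nonconstant smooth solution is called an \emph{$H$-sphere}. Its Hopf differential is holomorphic, hence zero, so it is a conformal branched immersion whose mean curvature (the sum of the principal curvatures) is $H$. Solutions are critical points of
$$
E(u)=D(u)-HV(u),\qquad D(u)=\frac12\int_{S^2}|\nabla u|^2,
$$
where $V(u)$ is the signed enclosed volume. The \emph{index} of an $H$-sphere is that of the form
$$
Q(\varphi)=\int_{S^2}\big(|\nabla\varphi|^2-q\varphi^2\big)\,dA,\qquad q=|\mathrm{II}|^2+\Ric(\nu,\nu),
$$
computed in the induced metric. Here $\nu$ is the unit normal and $\mathrm{II}$ the second fundamental form. The basic obstacle to a variational approach is that a bound on $E$ gives no bound on $D$.

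Existence is known for large $H$ \cite{Ye,PX} and in homogeneous three-spheres \cite{MMPR}. Zhou and Zhu \cite{ZZ} found closed surfaces of any prescribed constant mean curvature, with no control on the genus; see \cite{GaLi} for recent work with controlled genus. Rosenberg and Smith \cite{RS} conjectured that a three-sphere of positive sectional curvature contains an embedded $H$-sphere for every $H$. In some Berger spheres, for some $H$, all immersed $H$-spheres intersect themselves \cite{To,MMPR}, so one has to ask for \emph{immersed} spheres instead. This is also the class considered in the three-dimensional analogue of Arnold's conjecture on curves of constant curvature (see \cite{JM}).

The closest result is due to Cheng and Zhou \cite{CZ}; see \cite{GZ} for higher codimension. Using the monotonicity trick of Struwe \cite{St}, they found in every Riemannian three-sphere a \emph{possibly branched} $H$-sphere of index at most one for \emph{almost every} $H$. They reached a given value of $H$ under the condition
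\begin{equation}\label{ric}
\Ric+\tfrac12H^2g>0,
\end{equation}
which turns the index bound into an area bound. If only the trace of this condition is assumed, namely
\begin{equation}\label{scal}
R+\tfrac32H^2>0,
\end{equation}
the area bound depends on the number of branch points, which the index does not control.

We deal with both the curvature assumption and the branch points. Our plan is the one followed by Pellacci and Squassina \cite{PS}, building on \cite{St,Je}, for quasi-linear equations in $\R^N$. They use the monotonicity trick to select critical points of nearby problems with an additional property, namely symmetry. They then bound these exact solutions, rather than arbitrary Palais--Smale sequences, by the Poho\v zaev identity. Here the additional property is that the critical point either separates a sublevel set or lies at the bottom of a well of fixed depth. This lets us exclude branch points, and the Gauss--Bonnet formula then takes the place of the Poho\v zaev identity.

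We begin with the existence statement.

\begin{theorem}\label{main1}
Assume \eqref{scal}. Then $M$ contains an $H$-sphere of index at most one.
\end{theorem}

In particular, if $R\ge0$ there is an $H$-sphere for every $H>0$. To our knowledge this is new already for $M=S^3$. No topological assumption is made, and hyperbolic manifolds show that equality cannot be allowed in \eqref{scal}.

The proof looks at the component $B$ of $\{E<b\}$ containing the constant maps of volume zero, where $b$ is the Mountain Pass level. If $V$ is bounded above on $B$, the monotonicity trick gives approximate solutions with bounded Dirichlet energy. If it is not, we minimize in $B$ after adding a slowly varying function of $V$. This gives \emph{immersed} spheres with mean curvature close to $H$, and \eqref{scal} bounds their area. The case in which $E$ has no Mountain Pass geometry is treated separately.

Under the hypothesis of \cite{CZ} the branch points can be removed.

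\begin{theorem}\label{main2}
Assume \eqref{ric}. Then $M$ contains an immersed $H$-sphere of index one, which satisfies
\begin{equation}\label{area}
\int_{S^2}\big(R+\tfrac32H^2\big)\,dA\le24\pi .
\end{equation}
In particular, a three-sphere with $\Ric\ge0$ contains an immersed sphere of constant mean curvature $H$ for every $H>0$.
\end{theorem}

The idea is that an unstable direction and a branch point give two ways of lowering the energy, with disjoint supports. As in the min-max theory of Pitts \cite{Pi}, two such moves allow a path to go around the critical point.

\section{Proof of Theorem \ref{main1}}

We embed $M$ isometrically in $\R^n$ and let $\Pi$ be the nearest point projection, which is smooth within distance $2r_0$ of $M$. We write $S^2=\C\cup\{\infty\}$ and denote by $A(u)\le D(u)$ the area of a map $u$. We shall use that a smooth Beltrami coefficient on $S^2$ belongs to a unique diffeomorphism fixing $0,1,\infty$, which depends smoothly on parameters (see \cite{ES}).

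We recall some facts about an $H$-sphere $w$. It has finitely many branch points. Near one of order $m$, $|\nabla w|$ is $|z|^m$ times a smooth positive function, and $\nu$ extends smoothly. Thus $q\,dA$ is a smooth density on $S^2$. Since points have zero capacity, the index can be computed with functions vanishing near any given finite set. If $K$ is the Gauss curvature, the Gauss equation gives
\begin{equation}\label{gauss}
q=\tfrac12\big(R+H^2+|\mathrm{II}|^2\big)-K\ \ge\ \tfrac12\big(R+\tfrac32H^2\big)-K.
\end{equation}
A branch point is \emph{false} if near it $w$ is a branched covering of an embedded disc, and \emph{true} otherwise. We need three known results.
\begin{enumerate}
\item[(F1)] From a true branch point issue two regular $C^1$ arcs $\gamma_\pm$, with different initial directions, such that $w\circ\gamma_+=w\circ\gamma_-$ and the tangent planes of $w$ at $\gamma_+(t)$ and $\gamma_-(t)$ differ for $t>0$ (\cite{Gu}; see also \cite{MW}).
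\item[(F2)] If all branch points are false, then $w=\bar w\circ\pi$, where $\pi:S^2\to S^2$ is holomorphic and $\bar w$ is an immersed $H$-sphere \cite{GOR}.
\item[(F3)] A smooth solution of \eqref{eq} on $\C$ with finite energy extends smoothly to $S^2$. Indeed it is a weak solution on $S^2$, and weak solutions are smooth \cite{Ri}.
\end{enumerate}
In (F2), pulling back test functions shows that the index of $\bar w$ is at most that of $w$.

The a priori estimate below is the classical argument of Hersch and of Christodoulou and Yau \cite{CY}.

\begin{lemma}\label{limit}
An immersed $H$-sphere of index at most one satisfies \eqref{area}. Assume \eqref{scal}, and let $w_k$ be immersed $H_k$-spheres of index at most one, with $H_k\to H$. After conformal reparametrization, a subsequence converges in $C^\infty_{\rm loc}(\C)$ to an $H$-sphere of index at most one.
\end{lemma}

\begin{proof}
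By Hersch's lemma there is a conformal diffeomorphism $(x_1,x_2,x_3)$ onto the unit sphere whose components are orthogonal to the first eigenfunction of $Q$. Then $0\le\sum_iQ(x_i)=8\pi-\int q\,dA$. Since $\int K\,dA=4\pi$, \eqref{gauss} gives \eqref{area}.

Hence $D(w_k)=A(w_k)$ is bounded. Center the stereographic coordinate at a maximum point of $|\nabla w_k|$ and dilate it, so that the Euclidean gradient satisfies $|\nabla w_k|\le|\nabla w_k(0)|=2$. Elliptic estimates and (F3) give a nonconstant limit. The index bound passes to the limit, because we may use test functions vanishing near $\infty$ and near the branch points.
\end{proof}

The next two lemmas provide ways of lowering the energy of an $H$-sphere.

\begin{definition}
A \emph{deformation} of an $H$-sphere $w$, supported in a compact set $Z\subset\C$, is a path
$$
\Pi(w+\xi_\tau)\circ\phi_\tau^{-1},\qquad \tau\in[0,1],\quad \xi_0=0,\quad\phi_0=\mathrm{id}.
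$$
Here $\xi_\tau:S^2\to\R^n$ is smooth and supported in $Z$, with $|\xi_\tau|\le r_0$, and $\phi_\tau$ is a diffeomorphism of $S^2$ which fixes $\infty$ and is conformal outside $Z$. Both depend continuously on $\tau$ in $C^1$. If $\Delta D$ and $\Delta V$ are the increments of $D$ and $V$ along the path, and $\Lambda\ge0$, we set
$$
\E_\Lambda(\tau)=\Delta D(\tau)-H\,\Delta V(\tau)+\Lambda\,(\Delta V(\tau))^2 .
$$
\end{definition}

The first lemma compares the indices of area and energy, as in \cite{EM,CZ}.

\begin{lemma}\label{neg}
Let $w$ be an $H$-sphere of index at least $k$, and let $S\subset S^2$ be finite. Then $E''(w)$ is negative definite on a $k$-dimensional space of smooth sections of $w^*TM$ vanishing near $S$.
\end{lemma}

\begin{proof}
Let $\varphi$ vanish near the branch points. For small $t$, the map $w_t=\Pi(w+t\varphi\nu)$ induces a smooth Beltrami coefficient. Let $\phi_t$ be the corresponding diffeomorphism. Then $w_t\circ\phi_t^{-1}$ is conformal, so $E(w_t\circ\phi_t^{-1})=A(w_t)-HV(w_t)$. The velocity $\xi$ of this path at $t=0$ depends linearly on $\varphi$, and $E''(w)(\xi,\xi)=Q(\varphi)$ since $w$ is critical. Finally, $E''(w)$ is continuous in $W^{1,2}$, and sections vanishing near $S$ are dense.
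\end{proof}

The second lemma is Osserman's cut and paste \cite{Os,Gu,SW}, arranged so that the competitor is reached along a path of small cost.

\begin{lemma}\label{surgery}
Let $p\in S^2$ be a true branch point of an $H$-sphere $w$, and let $\Lambda\ge0$, $\delta>0$. There is a deformation of $w$, supported within distance $\delta$ of $p$, with $\max\E_\Lambda\le\delta$ and $\E_\Lambda(1)<0$.
\end{lemma}

\begin{proof}
By (F1) there is an orientation preserving bi-Lipschitz map $\Theta$, from a neighborhood of $0\in\C$ onto one of $p$, with $\Theta(\pm t)=\gamma_\pm(t)$ for small $t\ge0$. Let $T$ be a bi-Lipschitz homeomorphism of the closed first quadrant which is the identity outside a bounded set and satisfies $T(iy)=1-y$ for $0\le y\le1$. Extend $T$ to the other quadrants so that it commutes with the reflections in the axes. The extension preserves orientation and is bijective up to null sets. It is continuous except at the points $iy$ with $|y|<1$, where its one-sided limits are $\pm(1-|y|)$.

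For small $r>0$ put $T_r(z)=rT(z/r)$. Let $v=w\circ\Theta\circ T_r\circ\Theta^{-1}$ near $p$, and $v=w$ elsewhere. Since $w\circ\gamma_+=w\circ\gamma_-$, the map $v$ is Lipschitz, uniformly in $r$. It agrees with $w$ outside a compact subset of a disc $\Omega$ of radius $Cr$. Near $w(p)$ the volume form has a primitive $\vartheta$, and the volume increment of $v$ is $\int_\Omega(v^*\vartheta-w^*\vartheta)$. By a change of variables this increment is zero, and $A(v)=A(w)$.

Near $\Theta(ir/2)$, the map $v$ parametrizes two smooth half-sheets of mean curvature $H$, which meet along an arc with different tangent planes. Their outer conormals therefore satisfy $\eta_1+\eta_2\ne0$. Move these two half-sheets by the flow of a vector field $Y$ of small support. The first variation of $A-HV$ is the integral of $\langle Y,\eta_1+\eta_2\rangle$ over the arc, which is negative for a suitable $Y$. The square of the volume increment is of second order. So after a short time we obtain a Lipschitz map $v_1=\Pi(w+\xi)$, with $\xi$ supported in $\Omega$, such that
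\begin{equation}\label{gain}
|\xi|\le Cr,\qquad\int|\nabla\xi|^2\le Cr^2,\qquad A(v_1)-A(w)-H\Delta V+\Lambda(\Delta V)^2<0.
\end{equation}
The area and $\int_\Omega v_1^*\vartheta$ are continuous under uniformly bounded $W^{1,2}$ convergence. Using a logarithmic cutoff and mollifying, we can thus keep \eqref{gain} with $\xi$ smooth and zero near $p$. For small $r$ its support then lies in $\C$, even if $p=\infty$.

The deformation has two stages. The first is $\Pi(w+\tau\xi)$, along which $|\Delta D|+|\Delta V|\le Cr^2$. For the second, let $\mu$ be the Beltrami coefficient of the metric $v_1^*g+\eps g_{S^2}$. It vanishes outside the support of $\xi$, because $w$ is conformal. Let $\phi_\tau$ have coefficient $\tau\mu$, and follow $v_1\circ\phi_\tau^{-1}$. The volume does not change. The final energy is at most the area of the metric above, which tends to $A(v_1)$ as $\eps\to0$. As $D(w)=A(w)$, \eqref{gain} shows that $\E_\Lambda$ is negative at the end, if $\eps$ is small.

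At each point, the energy density of $v_1$ for the conformal structure $\tau\mu$ has the form $c_1k+c_2/k$, with $c_1,c_2\ge0$ independent of $\tau$ and $k=(1+\tau|\mu|)/(1-\tau|\mu|)$. By convexity in $k$, it is at most the sum of its values at $\tau=0$ and $\tau=1$. Hence $\E_\Lambda\le Cr^2$ in the second stage as well, and it suffices to take $r$ small.
\end{proof}

We turn to the approximating problems. Following Sacks and Uhlenbeck \cite{SU}, fix $\alpha>1$ close to $1$ and work in $W^{1,2\alpha}(S^2,M)$. On this manifold the one-form $\xi\mapsto\int\langle\xi,u_x\times u_y\rangle\,dx\,dy$ is closed, with periods in $\vol(M)\mathbb Z$. Given a smooth map $o$, let $\X(o)$ be the smallest covering of the component of $o$ on which this form has a primitive $V$, normalized by $V(o)=0$. It is a complete Finsler manifold. A point of $\X(o)$ is a map $u$ together with the volume $V(u)$ swept out by a homotopy from $o$ to $u$. For $\sigma>0$ and $\Psi\in C^\infty(\R)$ we consider the $C^2$ functional
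\begin{equation}\label{F}
F=D+\sigma P-\Psi(V),\qquad P(u)=\int_{S^2}\big((1+|\nabla u|^2)^\alpha-1\big).
\end{equation}

\begin{lemma}\label{ps}
If $P(u_k)$ and $V(u_k)$ are bounded and $\|F'(u_k)\|\to0$, then $(u_k)$ has a convergent subsequence. Critical points of $F$ are smooth and satisfy
\begin{equation}\label{EL}
\big(\operatorname{div}(a\nabla u)\big)^\top=-\Psi'(V(u))\,u_x\times u_y,\qquad a=1+2\alpha\sigma\big(1+|\nabla u|_{S^2}^2\big)^{\alpha-1},
\end{equation}
where $\top$ denotes the component tangent to $M$.
\end{lemma}

\begin{proof}
Along a subsequence, $u_k\to u$ weakly and uniformly, and $V(u_k)$ converges. Test $F'(u_k)$ with $d\Pi(u_k)(u_k-u)$. The volume term and the terms containing $d^2\Pi$ are $O(\|u_k-u\|_\infty)$. Hence $\int a_k\nabla u_k\cdot\nabla(u_k-u)\to0$, and uniform convexity of the integrand gives strong convergence. A critical point is H\"older continuous, and the right-hand side of \eqref{EL} is quadratic in $\nabla u$. The proof of \cite[Proposition 2.3]{SU} therefore applies: difference quotients give $u\in W^{2,2}$, and the linear theory gives smoothness when $\alpha-1$ is small.
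\end{proof}

\begin{proposition}\label{bubble}
Let $u_j$ be critical points of $F_j=D+\sigma_jP-\Psi_j(V)$ such that
\begin{gather*}
\sigma_j\to0,\qquad\sigma_jP(u_j)\to0,\qquad\sup_jD(u_j)<\infty,\qquad\inf_j\|\nabla u_j\|_\infty>0,\\
\Psi_j'(V(u_j))\to H',\qquad\limsup_j\|\Psi_j''\|_\infty\le2\Lambda .
\end{gather*}
Along a subsequence there are conformal coordinates, depending on $j$, in which $u_j$ converges in $C^1_{\rm loc}(\C)$ to an $H'$-sphere $w$. In these coordinates the following hold, with $H'$ in place of $H$ in $E$ and $\E_\Lambda$.
\begin{enumerate}
\item[(a)] For every deformation of $w$, uniformly in $\tau$,
$$
F_j\big(\Pi(u_j+\xi_\tau)\circ\phi_\tau^{-1}\big)-F_j(u_j)\le\E_\Lambda(\tau)+o(1).
$$
\item[(b)] Let $\Lambda=0$, and let $\xi$ range over a finite-dimensional subspace of $C^\infty_c(\C,\R^n)$. Then $F_j(\Pi(u_j+\xi))-F_j(u_j)\to E(\Pi(w+\xi))-E(w)$ in $C^2$ near $\xi=0$.
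\end{enumerate}
\end{proposition}

\begin{proof}
The numbers $t_j=1/\|\nabla u_j\|_\infty$ are bounded. Center the stereographic coordinate at a maximum point of $|\nabla u_j|$ and dilate it by $t_j$. The round metric becomes $\rho_j^2|dz|^2$, with $\rho_j=2t_j/(1+t_j^2|z|^2)$. In Euclidean norms, $|\nabla u_j|\le|\nabla u_j(0)|=2$ and
\begin{equation}\label{Pj}
P(u)+4\pi=\int_\C\rho_j^{2-2\alpha}\big(\rho_j^2+|\nabla u|^2\big)^\alpha\,dx\,dy .
\end{equation}
Dividing \eqref{EL} by $a\ge1$ gives $|\Delta u_j|\le2(\alpha-1)|\nabla^2u_j|+C$. As $\alpha-1$ is small, the Calder\'on--Zygmund inequality bounds $u_j$ in $W^{2,4}_{\rm loc}$. So a subsequence converges in $C^1_{\rm loc}$ to a nonconstant map $w$ of finite energy.

On compact sets $\rho_j$ is comparable to $t_j$. Hence \eqref{Pj} gives $P(u_j)+4\pi\ge c\,t_j^{2-2\alpha}$, and therefore
\begin{equation}\label{scale}
\sigma_jt_j^{2-2\alpha}\to0 .
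\end{equation}
Thus the coefficient $a$ tends to $1$ locally uniformly. By (F3), $w$ is an $H'$-sphere.

To prove (a), note that the increments of $D$ and $V$ along $\Pi(u_j+\xi_\tau)\circ\phi_\tau^{-1}$ are integrals over $Z$, because $\phi_\tau$ is conformal elsewhere and isotopies preserve $V$. They converge uniformly to $\Delta D$ and $\Delta V$. By \eqref{Pj},
$$
P(\Pi(u_j+\xi_\tau))\le P(u_j)+Ct_j^{2-2\alpha}.
$$
The maps $\phi_\tau$ fix $\infty$, so they are uniformly bi-Lipschitz on $\C$, and $\rho_j\circ\phi_\tau$ is uniformly comparable to $\rho_j$. Composition with $\phi_\tau^{-1}$ thus multiplies $P$ at most by a constant. By \eqref{scale}, $\sigma_jP$ tends to zero uniformly along the path. Taylor's formula for $\Psi_j$ now gives (a).

In (b), the increments of $D$ and $V$ converge with all their derivatives in $\xi$. By \eqref{Pj}, the increment of $\sigma_jP$ and its first two derivatives are $O(\sigma_jt_j^{2-2\alpha})$.
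\end{proof}

A well of positive depth produces a sphere without branch points.

\begin{proposition}\label{well}
Let $B\subset\X(o)$ be open and let $G=D-\Psi(V)$, with $\Psi''$ bounded. Suppose that $-\infty<m:=\inf_BG<b$ and that $G\ge b$ on $\partial B$. Suppose also that on $B\cap\{G<b\}$ the functions $D$ and $V$ are bounded and $\|\nabla u\|_\infty$ is bounded away from zero. Then for some $H'\in\Psi'(\R)$ there is an immersed $H'$-sphere of index at most one.
\end{proposition}

\begin{proof}
Let $\sigma_j\searrow0$ and $F_j=G+\sigma_jP$. Then $m_j:=\inf_BF_j\to m$. For large $j$, Ekeland's principle on $\overline B$ and Lemma \ref{ps} give a minimizer $u_j\in B$. Moreover $\sigma_jP(u_j)\le m_j-m\to0$. So Proposition \ref{bubble} applies to a subsequence and gives an $H'$-sphere $w$.

No deformation of $w$ can satisfy both $\max\E_\Lambda\le(b-m)/2$ and $\E_\Lambda(1)<0$. Otherwise, for large $j$, the path in Proposition \ref{bubble}(a) would stay in $\{F_j<b\}$, hence in $B$, and would end below $m_j$.

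By Lemma \ref{surgery}, $w$ therefore has no true branch point. If its index were at least two, Lemma \ref{neg} would give $\xi$, vanishing near $\infty$, with negative second variation and $V'(w)\xi=0$. Along $\Pi(w+t\xi)$ we would have $\E_\Lambda=-ct^2+O(t^3)$ with $c>0$, which is also excluded. We conclude by (F2).
\end{proof}

Now let $o$ be a constant map. An integral $2$-cycle of small mass $a$ in $M$ bounds a current of mass at most $Ca^{3/2}$, and two fillings differ by a multiple of $M$. Hence there is $d\in(0,\vol(M))$ such that
\begin{equation}\label{iso}
(H+1)\operatorname{dist}\big(V(u),\vol(M)\mathbb Z\big)\le D(u)/8\qquad\text{if }D(u)\le d .
\end{equation}
Along a path in $\{D\le d\}$, the multiple of $\vol(M)$ nearest to $V$ is constant. If $E$ takes a negative value on $\X(o)$, we set
$$
b=\inf\big\{\max E\circ\gamma:\ \gamma\in C([0,1],\X(o)),\ \gamma(0)=o,\ E(\gamma(1))<0\big\}.
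$$
By \eqref{iso}, $b\ge3d/4$. The \emph{basin} $B$ is the component of $o$ in $\{E<b\}$. It satisfies
\begin{equation}\label{basin}
0\le E<b\ \text{ on }B,\qquad E=b\ \text{ on }\partial B .
\end{equation}

\begin{definition}
A critical point $u$ of a functional \eqref{F} is \emph{separating} if the following holds for every smooth $\xi:S^2\to\R^n$ with $\partial_t^2F(\Pi(u+t\xi))|_{t=0}<0$: for small $t>0$, the points $\Pi(u+t\xi)$ and $\Pi(u-t\xi)$ lie in different components of $\{F<F(u)\}$.
\end{definition}

Here is the form of the monotonicity trick that we need. Step 2 of its proof follows \cite{St,Je}, and Step 4 adapts an argument of Hofer \cite{Ho}. For the use of the trick to control a Sacks--Uhlenbeck term, see \cite{La}.

\begin{proposition}\label{trick}
Assume that $E$ takes a negative value and that $\sup_BV<\infty$. Then there are functionals $F_j$ and separating critical points $u_j$ which satisfy the hypotheses of Proposition \ref{bubble} with $H'=H$ and $\Lambda=0$.
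\end{proposition}

\begin{proof}
\emph{Step 1: a monotone family.} Let $v=\sup_BV+1$. Fix smooth nondecreasing functions $\chi$ and $\zeta$ such that $\chi=0$ on $(-\infty,v]$, $\chi=1$ on $[v+1,\infty)$, $\zeta=0$ on $(-\infty,v+1]$, and $\zeta'=1$ near $+\infty$.

Let $\eps\in(0,d/40)$ be small. Take a path from $o$ to $\{E<0\}$ on which $E<b+\eps/2$, and stop it if it reaches $\{V=v+1\}$. Call the resulting path $\gamma_0$ and its end point $e$. Then $e\notin B$. Choose $\theta\in(0,1)$ with $\theta P\le1/2$ on $\gamma_0$. For $s\in(0,\eps]$ put
$$
F_s=E-2\eps\chi(V)+sL,\qquad L=\theta P+\zeta(V)\ge0 .
$$
This is of the form \eqref{F}, with $\sigma=s\theta$ and $\Psi(V)=HV+2\eps\chi(V)-s\zeta(V)$. For small $\eps$ we have $|\Psi'|\le H+1$.

By construction $F_s(o)=0$, $F_s(e)<b$, and $F_s\le b+\eps$ on $\gamma_0$. Every path from $o$ to $e$ meets $\partial B$, where $F_s\ge b$. So the Mountain Pass level $c(s)$ of $F_s$ between $o$ and $e$ is a nondecreasing function from $(0,\eps]$ to $[b,b+\eps]$. Fix $s\in(0,\eps)$ at which $c'(s)$ exists and is at most $2$. Write $F=F_s$ and $c=c(s)$.

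\emph{Step 2: special paths.} Let $\delta_k\searrow0$. For large $k$ there are paths $\gamma_k$ from $o$ to $e$ on which
$$
F\le F+\delta_kL=F_{s+\delta_k}\le c+4\delta_k .
$$
We claim that
\begin{equation}\label{top}
L(y)\le5\quad\text{and}\quad D(y)\ge d/4\qquad\text{if $y\in\gamma_k$ and $F(y)\ge c-\delta_k$.}
\end{equation}
The first bound is immediate, and gives $\sigma P(y)\le5\eps$. Suppose that $D(y)<d/4$. By \eqref{iso}, $\Psi(V)$ varies by at most $d/4$ along any path in $\{D\le d\}$. If $\gamma_k$ stays in this set from $o$ to $y$, then $F(y)\le d/2+5\eps$. Otherwise, the last point $y'$ before $y$ with $D(y')=d$ satisfies $F(y')\ge F(y)+d/2-5\eps$. Since $c\ge3d/4$, both are impossible for large $k$.

\emph{Step 3: deformation.} Let $Y=\{L\le5,\ D\ge d/4\}$, and let $\K$ be the set of critical points of $F$ in $Y$ at level $c$. The functions $P$ and $V$ are bounded on $Y\cap\{|F-c|\le1\}$, so $\K$ is compact by Lemma \ref{ps}. We show that for every open set $N\supset\K$ there is a path from $o$ to $e$ in $\{F<c\}\cup N$. In particular $\K$ is not empty.

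Let $N$ contain the $2r$-neighborhood of $\K$. By Lemma \ref{ps} there is $\rho\in(0,r)$ such that $\|F'\|\ge\rho$ within distance $\rho$ of
$$
Y'=\{y\in Y:\ |F(y)-c|\le\rho,\ \operatorname{dist}(y,\K)\ge r\}.
$$
Move $\gamma_k$ for time $\rho$ along a descending pseudo-gradient field of norm at most one, normalized where $\|F'\|\ge\rho$. This does not increase $F$, and it lowers $F$ on $Y'$ by an amount independent of $k$. Points within distance $r$ of $\K$ stay in $N$. By \eqref{top}, for large $k$ the new path lies in $\{F<c\}\cup N$. Adding the trajectories of $o$ and $e$ restores the end points.

\emph{Step 4: a separating point.} Suppose that no point of $\K$ is separating. For $u\in\K$ there are then $\xi$ and $t_0>0$ with the following properties, for all $y$ in a neighborhood $N_u$ of $u$. The function $t\mapsto F(\Pi(y+t\xi))$ is strictly concave on $[-t_0,t_0]$, and both points $\Pi(y\pm t_0\xi)$ lie in one component $C(u)$ of $\{F<c\}$.

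A concave function is nonincreasing as $t$ moves away from $0$ in at least one direction. Hence $N_u\cap\{F<c\}\subset C(u)$, and also $u\in\overline{C(u)}$. It follows that $u\mapsto C(u)$ is locally constant on $\K$.

Let $C_o$ be the component of $o$. The sets $\{C(u)=C_o\}$ and $\{C(u)\ne C_o\}$ are compact. They have disjoint open neighborhoods $N_1$ and $N_2$, each contained in the union of the corresponding sets $N_u$. Then
$$
C_o\cup N_1\qquad\text{and}\qquad(\{F<c\}\setminus C_o)\cup N_2
$$
are disjoint open sets, containing $o$ and $e$ respectively. This contradicts Step 3.

Finally, let $\eps=\eps_j\to0$, and let $u_j\in\K$ be separating. Then $\sigma_j\le\eps_j$, $\sigma_jP(u_j)\le5\eps_j$, and $\Psi_j'\to H$, $\Psi_j''\to0$ uniformly. Since $\zeta(V(u_j))\le5$, the volumes are bounded above. As $F_j(u_j)\le b+\eps_j$, we get $d/4\le D(u_j)\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{main1} concluded}
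Let $o$ be a constant map. There are four cases.

\emph{Case 1: $E$ takes a negative value on $\X(o)$, and $\sup_BV<\infty$.} Propositions \ref{trick} and \ref{bubble} give an $H$-sphere $w$. Suppose that its index is at least two. By Lemma \ref{neg} and Proposition \ref{bubble}(b), for large $j$ the function $\xi\mapsto F_j(\Pi(u_j+\xi))$ has a nondegenerate maximum at the origin of some plane. A punctured disc is connected, so $u_j$ is not separating, a contradiction.

\emph{Case 2: $E$ takes a negative value on $\X(o)$, and $\sup_BV=\infty$.} We add a nonlinear function of the volume, a device also used in \cite{MZ}. Fix a smooth $\psi\ge0$ with $\psi(1)=0$ and $\psi=1$ outside $(1/2,2)$. Take $y_k\in B$ with $v_k=V(y_k)\to\infty$, and put
$$
G_k=E+b\,\psi(V/v_k).
$$
By \eqref{basin}, $0\le\inf_BG_k\le E(y_k)<b$, and $G_k\ge b$ on $\partial B$. On $B\cap\{G_k<b\}$ we have $v_k/2<V<2v_k$, and hence $Hv_k/2\le D\le b+2Hv_k$. Proposition \ref{well} gives an immersed $H_k$-sphere of index at most one, with $|H_k-H|\le b\|\psi'\|_\infty/v_k$. Lemma \ref{limit} concludes this case.

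In the remaining cases $E\ge0$ on $\X(o)$. Uniformizing $u^*g+\eps g_{S^2}$ and letting $\eps\to0$, we get $HV(u)\le A(u)$ for smooth $u$. By reflection and approximation, every Lipschitz map $U$ from the closed three-ball $\mathbb B$ to $M$ satisfies
\begin{equation}\label{lin}
H\,\Big|\int_{\mathbb B}U^*\vol\Big|\le A(U|_{\partial\mathbb B}).
\end{equation}

\emph{Case 3: \eqref{lin} holds and $\pi_2(M)\ne0$.} Let $o'$ be a smooth noncontractible sphere. Regard $S^2$ as a disc with its boundary collapsed. A homotopy from $o'$ to $u$ then becomes a map of a ball whose boundary has area $A(u)+A(o')$. Thus $H|V|\le D+D(o')$ on $\X(o')$. For $0<H'<H$ it follows that
$$
G:=D-H'V\ge(1-H'/H)D-D(o').
$$
Maps with small $\|\nabla u\|_\infty$ are contractible. So Proposition \ref{well} applies to the open set $\X(o')$, whose boundary is empty, and gives an immersed $H'$-sphere of index at most one. Let $H'\nearrow H$ and use Lemma \ref{limit}.

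\emph{Case 4: \eqref{lin} holds and $\pi_2(M)=0$.} We show that this cannot happen. If the universal cover $\widetilde M$ were compact, Hurewicz's theorem would give a map $S^3\to M$ of nonzero degree, contradicting \eqref{lin}. So $\widetilde M$ is noncompact, and hence contractible. We adapt the classical obstruction to positive scalar curvature on aspherical manifolds. It rests on three known results, which are used only here.
\begin{enumerate}
\item[(i)] For every $\ell>0$ there is a smooth Jordan curve in $\widetilde M$ which is not contractible in its $\ell$-neighborhood \cite{GL,CL}.
\item[(ii)] Suppose that $H'|V|\le\kappa A$ for all spheres in $\widetilde M$, with $\kappa<1$. Then every smooth Jordan curve bounds a conformal disc of mean curvature $H'$, continuous up to the boundary and smooth inside, which minimizes $D-H'V$ among spanning discs \cite{DS}. A minimizing disc has no interior branch points \cite{Gu}.
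\item[(iii)] Suppose that $\int(|\nabla\varphi|^2+(K-c)\varphi^2)\,dA\ge0$ for all compactly supported $\varphi$ on a noncompact surface, with $c>0$. Then every point of a compact subdomain is within distance $2\pi/\sqrt{3c}$ of its boundary. This is the Schoen--Yau radius estimate; see \cite{Ro}.
\end{enumerate}
Choose $H'\in(0,H)$ with $c:=\frac12\min(R+\frac32H'^2)>0$. By \eqref{lin}, (ii) applies with $\kappa=H'/H$. By almost conformal reparametrization, the minimizing disc also minimizes $A-H'V$. So $Q\ge0$ on compactly supported functions. By \eqref{gauss} and (iii), the disc lies within distance $2\pi/\sqrt{3c}$ of its boundary curve. This contradicts (i). \qed

\section{Proof of Theorem \ref{main2}}

The sphere of Theorem \ref{main1} was obtained either as a limit of separating critical points or as a limit of immersed spheres. We treat the two possibilities in turn.

\begin{lemma}\label{nobranch1}
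Let $w$ be the $H$-sphere given by Propositions \ref{trick} and \ref{bubble}. If its index is positive, it has no true branch point.
\end{lemma}

\begin{proof}
Suppose that $p$ is a true branch point. By Lemma \ref{neg} there are a section $\xi$, vanishing near $p$ and $\infty$, and numbers $t_0,\delta>0$ such that $h(t)=E(\Pi(w+t\xi))-E(w)$ satisfies
$$
h''<0\ \text{ and }\ h\le0\ \text{ on }[-t_0,t_0],\qquad h(\pm t_0)\le-2\delta .
$$
Lemma \ref{surgery} gives a deformation $(\xi_\tau,\phi_\tau)$, with support disjoint from that of $\xi$, such that $\max\E_0\le\delta$ and $\E_0(1)<0$. Since $\phi_\tau$ is conformal on the support of $\xi$,
$$
E\big(\Pi(w+t\xi+\xi_\tau)\circ\phi_\tau^{-1}\big)-E(w)=h(t)+\E_0(\tau).
$$
This is negative on the polygonal path in the $(t,\tau)$-plane with vertices $(t_0,0)$, $(t_0,1)$, $(-t_0,1)$, $(-t_0,0)$. Preceded by the segment from $(0,0)$ to $(t_0,0)$, that path defines a deformation. By Proposition \ref{bubble}(a), for large $j$ the points $\Pi(u_j\pm t_0\xi)$ lie in the same component of $\{F_j<F_j(u_j)\}$.

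By Proposition \ref{bubble}(b), for large $j$ the function $t\mapsto F_j(\Pi(u_j+t\xi))$ has negative second derivative on $[-t_0,t_0]$. Its first derivative vanishes at $0$. So all the points $\Pi(u_j+t\xi)$ with $0<|t|\le t_0$ lie in that same component. This is impossible, because $u_j$ is separating.
\end{proof}

\begin{lemma}\label{nobranch2}
Let $w$ be the limit of the spheres $w_k$ in Lemma \ref{limit}. If its index is positive, it is an immersion.
\end{lemma}

\begin{proof}
Let $p\in S^2$, possibly $p=\infty$, and let $m\ge0$ be its branching order. Choose $\varphi$ with $Q(\varphi)<0$ which vanishes near $p$, near $\infty$ and near the branch points. We mark the quantities belonging to $w_k$ with a subscript $k$. For large $k$ we have $Q_k(\varphi)<0$. As $w_k$ has index at most one, $Q_k\ge0$ on functions supported in a fixed small disc $\Omega$ centered at $p$.

Given $\eps>0$, choose $\eta\in C_c^\infty(\Omega)$, equal to $1$ near $p$, with $\int(|\nabla\eta|^2+|q|\eta^2)\,dA<\eps$. Then choose a disc $\Omega'\subset\{\eta=1\}$, centered at $p$, so small that the total geodesic curvature of $w|_{\partial\Omega'}$ exceeds $2\pi(m+1)-\eps$.

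On $\overline\Omega\setminus\Omega'$ the maps $w_k$ converge smoothly to an immersion. Hence $Q_k(\eta)\ge0$ gives $\int_{\Omega'}q_k\,dA_k<\eps$ for large $k$. On the other hand, $q_k\ge-K_k$ by \eqref{gauss} and \eqref{scal}. Since $w_k$ is immersed, the Gauss--Bonnet formula yields, for large $k$,
$$
\int_{\Omega'}q_k\,dA_k\ge-\int_{\Omega'}K_k\,dA_k>2\pi m-\eps .
$$
As $\eps$ is arbitrary, $m=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main2} concluded}
Condition \eqref{ric} implies \eqref{scal}. It also gives $q\ge\frac12H^2+\Ric(\nu,\nu)>0$ on every $H$-sphere, so $Q(1)<0$ and the index is positive. Let $w$ be the sphere constructed in the proof of Theorem \ref{main1}. In Case 1, Lemma \ref{nobranch1} and (F2) give an immersed $H$-sphere of index at most one. In Cases 2 and 3, $w$ itself is immersed, by Lemma \ref{nobranch2}. In every case the index is exactly one, and \eqref{area} follows from Lemma \ref{limit}. \qed

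\begin{remark}
In a closed hyperbolic manifold with $H=2$, the left-hand sides of \eqref{ric} and \eqref{scal} vanish, and there is no $H$-sphere. Indeed, such a sphere would lift to hyperbolic space. If $r$ is the distance from a point, then $\Delta\cosh r\ge2\cosh r-H\sinh r>0$ on the sphere, which is impossible. So both hypotheses are sharp among closed three-manifolds. Geodesic spheres in space forms give equality in \eqref{area}.

Under \eqref{scal} alone, the proofs give an $H$-sphere which is immersed or has index zero. We do not know whether branch points can be avoided in the second alternative.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CZ} D.R. Cheng, X. Zhou, Existence of constant mean curvature 2-spheres in Riemannian 3-spheres, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{CL} O. Chodosh, C. Li, Generalized soap bubbles and the topology of manifolds with positive scalar curvature, \emph{Ann. of Math.} 199 (2024).

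\bibitem{CY} D. Christodoulou, S.-T. Yau, Some remarks on the quasi-local mass, \emph{Contemp. Math.} 71 (1988).

\bibitem{DS} F. Duzaar, K. Steffen, Parametric surfaces of least $H$-energy in a Riemannian manifold, \emph{Math. Ann.} 314 (1999).

\bibitem{ES} C.J. Earle, A. Schatz, Teichm\"uller theory for surfaces with boundary, \emph{J. Differential Geom.} 4 (1970).

\bibitem{EM} N. Ejiri, M. Micallef, Comparison between second variation of area and second variation of energy of a minimal surface, \emph{Adv. Calc. Var.} 1 (2008).

\bibitem{GaLi} F. Gaia, X. Li, Existence of constant mean curvature surfaces with controlled topology in 3-manifolds, arXiv:2602.16635.

\bibitem{GZ} R. Gao, M. Zhu, Min-max theory and existence of $H$-spheres with arbitrary codimensions, preprint (2024).

\bibitem{GL} M. Gromov, H.B. Lawson, Positive scalar curvature and the Dirac operator on complete Riemannian manifolds, \emph{Publ. Math. IH\'ES} 58 (1983).

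\bibitem{Gu} R. Gulliver, Regularity of minimizing surfaces of prescribed mean curvature, \emph{Ann. of Math.} 97 (1973).

\bibitem{GOR} R. Gulliver, R. Osserman, H.L. Royden, A theory of branched immersions of surfaces, \emph{Amer. J. Math.} 95 (1973).

\bibitem{Ho} H. Hofer, A geometric description of the neighbourhood of a critical point given by the mountain-pass theorem, \emph{J. London Math. Soc.} 31 (1985).

\bibitem{Je} L. Jeanjean, On the existence of bounded Palais--Smale sequences and application to a Landesman--Lazer-type problem set on $\R^N$, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 129 (1999).

\bibitem{JM} L.L. Junior, I. Miranda, Spheres with transitive families of CMC hypersurfaces, arXiv:2611.08423.

\bibitem{La} T. Lamm, Energy identity for approximations of harmonic maps from surfaces, \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem{MZ} L. Mazurowski, X. Zhou, Infinitely many half-volume constant mean curvature hypersurfaces via min-max theory, preprint (2024).

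\bibitem{MMPR} W.H. Meeks III, P. Mira, J. P\'erez, A. Ros, Constant mean curvature spheres in homogeneous three-spheres, \emph{J. Differential Geom.} 120 (2022).

\bibitem{MW} M. Micallef, B. White, The structure of branch points in minimal surfaces and in pseudoholomorphic curves, \emph{Ann. of Math.} 141 (1995).

\bibitem{Os} R. Osserman, A proof of the regularity everywhere of the classical solution to Plateau's problem, \emph{Ann. of Math.} 91 (1970).

\bibitem{PX} F. Pacard, X. Xu, Constant mean curvature spheres in Riemannian manifolds, \emph{Manuscripta Math.} 128 (2009).

\bibitem{PS} B. Pellacci, M. Squassina, Mountain pass solutions for quasi-linear equations via a monotonicity trick, \emph{J. Math. Anal. Appl.} 381 (2011).

\bibitem{Pi} J.T. Pitts, \emph{Existence and Regularity of Minimal Surfaces on Riemannian Manifolds}, Princeton University Press, 1981.

\bibitem{Ri} T. Rivi\`ere, Conservation laws for conformally invariant variational problems, \emph{Invent. Math.} 168 (2007).

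\bibitem{Ro} H. Rosenberg, Constant mean curvature surfaces in homogeneously regular 3-manifolds, \emph{Bull. Austral. Math. Soc.} 74 (2006).

\bibitem{RS} H. Rosenberg, G. Smith, Degree theory of immersed hypersurfaces, \emph{Mem. Amer. Math. Soc.} 265 (2020).

\bibitem{SU} J. Sacks, K. Uhlenbeck, The existence of minimal immersions of 2-spheres, \emph{Ann. of Math.} 113 (1981).

\bibitem{SW} K. Steffen, H.C. Wente, The non-existence of branch points in solutions to certain classes of Plateau type variational problems, \emph{Math. Z.} 163 (1978).

\bibitem{St} M. Struwe, The existence of surfaces of constant mean curvature with free boundaries, \emph{Acta Math.} 160 (1988).

\bibitem{To} F. Torralbo, Rotationally invariant constant mean curvature surfaces in homogeneous 3-manifolds, \emph{Differential Geom. Appl.} 28 (2010).

\bibitem{Ye} R. Ye, Foliation by constant mean curvature spheres, \emph{Pacific J. Math.} 147 (1991).

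\bibitem{ZZ} X. Zhou, J.J. Zhu, Min-max theory for constant mean curvature hypersurfaces, \emph{Invent. Math.} 218 (2019).

\end{thebibliography}

\end{document}
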